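\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\ad}{\operatorname{ad}}

\title{On the growth of Birkhoff normal forms\\ at singular points of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We determine the Gevrey order of the Birkhoff normal form of a typical
  analytic Hamiltonian at a non-resonant singular point with arbitrary
  complex eigenvalues. It equals $1+\tau$, where $\tau$ is the Diophantine
  exponent of the eigenvalues, and it is attained by almost every cubic
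  Hamiltonian. This decides P\'erez-Marco's alternative between convergence
  and generic divergence for every non-resonant quadratic part.
\end{abstract}

\noindent\textbf{Keywords:} Birkhoff normal form, divergent series, Gevrey
order, small divisors, focus-focus singularity.

\noindent\textbf{Math. Class.:} 37J40, 37G05, 70K45, 32U15.

\section{Introduction}

At a singular point whose eigenvalues satisfy no resonance relation, a
Hamiltonian has a single formal symplectic invariant. It is a power series
$N$ in the action variables, the Birkhoff normal form. For smooth
Hamiltonians the higher coefficients of $N$ are arbitrary, by Borel's lemma.
For analytic ones they are not, and one would like to know how fast they
grow. Siegel \cite{siegel} showed that the normalising \emph{transformation}
diverges in general, but this gives no information on $N$ itself. If there
are $n$ degrees of freedom and the eigenvalues are
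$\pm\lambda_1,\dots,\pm\lambda_n$, then $N$ is known to converge in the
following situations:
\begin{itemize}
\item $n=1$, by the isochore Morse lemma (see Vey \cite{vey});
\item $n=2$ and $\lambda_2/\lambda_1$ is not real (Moser \cite{moser});
\item the system is analytically integrable (Ito \cite{ito}).
\end{itemize}
The first two conditions involve only the quadratic part of the Hamiltonian.

Eliasson asked whether $N$ can diverge at all (see
\cite{perez-marco,krikorian}). P\'erez-Marco \cite{perez-marco} proved that,
for each non-resonant quadratic part, $N$ is either always convergent or
generically divergent; his argument does not tell which. Gong \cite{gong}
found divergent examples for some Liouville eigenvalues. The \emph{elliptic}
case was then settled in favour of divergence, by Krikorian
\cite{krikorian} for symplectic maps and by Fayad \cite{fayad} for flows
with $n\geq2$. Over $\CM$, rescaling time and adding uncoupled degrees of
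freedom carries Fayad's result to every spectrum in which two of the
$\lambda_j$ have a real ratio. To our knowledge, three questions were left
open. a) Which alternative holds for the remaining spectra? Among real
systems, these include a focus-focus block coupled with an oscillator, or
with a second focus-focus block. b) What is the exact rate of divergence?
c) Does divergence occur for polynomial Hamiltonians?

The present article answers the three questions with one theorem. Its proof
uses P\'erez-Marco's idea of applying potential theory to the coefficients
of $N$, seen as polynomials in the Hamiltonian. This reduces the problem to
a second derivative of $N$ with respect to a coupling, which has poles at
the resonances. That such poles cause divergence is an idea of Poincar\'e;
it underlies the examples of \cite{fayad} and is developed by Garay and van
Straten in \cite{garay}. What we add is a family of \emph{cubic}
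Hamiltonians in which the residue at a given resonance can be bounded from
below, and an estimate that turns this residue into the sharp growth rate.
The matching upper bound is of a kind familiar from effective stability
\cite{giorgilli,popov}; we prove it in the form we need.

\section{Statement of the result}

We work in $\CM^{2n}$, with coordinates $(x,y)$, Poisson bracket
\[
\{f,g\}=\sum_j\bigl(\partial_{y_j}f\,\partial_{x_j}g
 -\partial_{x_j}f\,\partial_{y_j}g\bigr),
\]
and actions $w_j=x_jy_j$. Real Hamiltonians are discussed in
Section~\ref{sec:further}. We write $O(d)$ for a series in $(x,y)$ with no
term of degree less than $d$. For $k\in\ZM^n$ we set $|k|=\max|k_j|$ and
$\pr{k}{\lambda}=\sum k_j\lambda_j$.

\begin{defi}
  A vector $\lambda\in\CM^n$ is \textbf{non-resonant} if
  $\pr{k}{\lambda}\neq0$ for all $k\in\ZM^n\setminus\{0\}$. Its
  \textbf{exponent} is then
  \[
  \tau(\lambda)=\limsup_{|k|\to\infty}
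  \frac{-\ln|\pr{k}{\lambda}|}{\ln|k|}\in[-1,+\infty].
  \]
\end{defi}

If $n=1$, or if $n=2$ and $\lambda_2/\lambda_1\notin\RM$, then
$|\pr{k}{\lambda}|$ is comparable to $|k|$ and $\tau(\lambda)=-1$. In all
other cases $\tau(\lambda)\geq1/2$. Indeed, the pigeonhole principle applied
to the numbers $\pr{k}{\lambda}$, $k\in\{0,\dots,K\}^n$, gives
$\tau(\lambda)\geq n/2-1$ when $n\geq3$, and $\tau(\lambda)\geq1$ when $n=2$
and the ratio is real.

Fix a non-resonant $\lambda$, let $H_2=\pr{\lambda}{w}$, and let
$\mathcal{H}_\lambda$ be the set of convergent series $H=H_2+O(3)$. By
Birkhoff's theorem, for every formal series $H=H_2+O(3)$ there is a unique
$N_H\in\CM[[w]]$ such that $H\circ\Phi=N_H(w)$ for some formal symplectic
map $\Phi$ tangent to the identity. We denote by $N_m(H)$ the homogeneous
part of $N_H$ of degree $m$ in $w$, and by $|N_m(H)|$ the sum of the moduli
of its coefficients.

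\begin{defi}
  The \textbf{Gevrey order} $s(H)\in[0,+\infty]$ of the normal form is the
  infimum of the $s\geq0$ for which there is a constant $C$ such that
  \[
  |N_m(H)|\leq(Cm^s)^m\qquad\text{for all }m\geq1.
  \]
\end{defi}

A convergent normal form has order $0$. Let $\mathcal{C}$ be the finite
dimensional space of homogeneous cubic polynomials on $\CM^{2n}$. A subset
of $\mathcal{C}$ is \emph{pluripolar} if some plurisubharmonic function, not
identically $-\infty$, equals $-\infty$ on it. Such a set has measure zero,
and so has its intersection with any real form of $\mathcal{C}$. A countable
union of pluripolar sets is pluripolar (see \cite{klimek}).

\begin{theo}
  \label{theo:main}
  Let $\lambda\in\CM^n$ be non-resonant and let $H\in\mathcal{H}_\lambda$.
  \begin{enumerate}
  \item One has $s(H)\leq1+\tau(\lambda)$.
  \item For all $P\in\mathcal{C}$ outside a pluripolar set,
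    $s(H+P)=1+\tau(\lambda)$.
  \end{enumerate}
\end{theo}

The value $\tau(\lambda)=+\infty$ is allowed; the typical normal form then
belongs to no Gevrey class. Together with the two classical convergence
results \cite{vey,moser} recalled in the introduction, the theorem decides
P\'erez-Marco's alternative.

\begin{coro}
  \label{coro:alternative}
  The series $N_H$ converges for all $H\in\mathcal{H}_\lambda$ if and only
  if $n=1$, or $n=2$ and $\lambda_2/\lambda_1\notin\RM$. For every other
  non-resonant $\lambda$, the normal form of $H_2+P$ diverges for almost
  every $P\in\mathcal{C}$.
\end{coro}

Section~\ref{sec:normal} contains two general lemmas on the normal form, and
the first part of the theorem is deduced in Section~\ref{sec:upper}. For the
second part we study two cubic models in Section~\ref{sec:models}, and
couple them in Section~\ref{sec:lower}.

\section{The normal form and its second variation}
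\label{sec:normal}

The \emph{weight} of a monomial $x^ay^b$ is $a-b\in\ZM^n$. We write $f_l$
for the part of weight $l$ of a series $f$, so that $f_0$ is a series in
$w$. One has
\begin{equation}
  \label{equ:monomials}
  \{x^ay^b,x^cy^d\}=\sum_j(b_jc_j-a_jd_j)\,\frac{x^{a+c}y^{b+d}}{w_j}.
\end{equation}
Hence, if $h$ is a series in $w$ and $f$, $g$ have weights $l$, $-l$,
\begin{equation}
  \label{equ:brackets}
  \{h,f\}=\pr{l}{\nabla h}\,f,\qquad \{f,g\}=-\pr{l}{\partial_w}(fg).
\end{equation}

Let $H=h(w)+R$, where $h=\pr{\lambda}{w}+\cdots$ and $R=O(3)$ are formal
series. Let $\mathcal{E}$ be the space of series $f=O(3)$ with $f_0=0$, and
put $\pi f=f-f_0$. By \eqref{equ:brackets}, $L=\{h,\cdot\}$ is a bijection
of $\mathcal{E}$ which preserves the order of vanishing. For
$u\in\mathcal{E}$, set $\chi=L^{-1}u$ and $\ad_\chi=\{\chi,\cdot\}$. Since
$\ad_\chi h=-u$,
\[
e^{\ad_\chi}H=h+R-u+Q(u),\qquad
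Q(u)=\sum_{j\geq1}\ad_\chi^j\Bigl(\frac{R}{j!}-\frac{u}{(j+1)!}\Bigr).
\]
This is a series in $w$ exactly when
\begin{equation}
  \label{equ:fixed}
  u=\pi(R+Q(u)).
\end{equation}
If $u-u'=O(d)$ then $Q(u)-Q(u')=O(d+1)$. Therefore \eqref{equ:fixed} has a
unique solution, obtained by iteration from $u=0$, and each coefficient is
reached after finitely many steps. The formula
$f\circ\Phi=e^{\ad_\chi}f$ defines a normalising map $\Phi$, and
$N_H=h+(R+Q(u))_0$.

Taking $h=H_2$, we see that each coefficient of $N_m(H)$ is a polynomial in
the Taylor coefficients of $R$. It is homogeneous of degree $2m-2$ if the
coefficient of a monomial of degree $d$ is counted with degree $d-2$. In
particular:
\begin{equation}
  \label{equ:top}
  \parbox{0.85\textwidth}{\itshape
    $N_m(H+P)$ is a polynomial of degree at most $2m-2$ in
    $P\in\mathcal{C}$, whose homogeneous part of degree $2m-2$ is
    $N_m(H_2+P)$.}
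\end{equation}

Given an integer $D\geq3$ and $\rho>0$, we use the truncated norm
\[
\Bigl\|\sum f_{ab}\,x^ay^b\Bigr\|
=\sum_{\deg x^ay^b\leq D}|f_{ab}|\,\rho^{\deg x^ay^b},
\]
which satisfies $\|fg\|\leq\|f\|\,\|g\|$.

\begin{lemm}
  \label{lemm:estimate}
  Assume that $\|R\|\leq\epsilon$, that $\|L^{-1}u\|\leq M\|u\|$ on
  $\mathcal{E}$, and that $8D^2M\epsilon\leq\rho^2$. Then
  $\|N_H-h\|\leq2\epsilon$. Moreover the parts of degree less than $D$ of
  $x_j\circ\Phi$ and $y_j\circ\Phi$ have norm at most $2\rho$.
\end{lemm}
\begin{proof}
  The terms in question depend only on the terms of degree at most $D$ of
  $R$ and $\chi$, so we may truncate all series at degree $D$. Then
  \eqref{equ:monomials} gives $\|\{f,g\}\|\leq D^2\rho^{-2}\|f\|\,\|g\|$.
  If $\|u\|\leq2\epsilon$, the operator $\ad_\chi$ therefore has norm at
  most $1/4$, and $\|Q(u)\|\leq3\epsilon(e^{1/4}-1)\leq\epsilon$. Thus the
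  iteration of \eqref{equ:fixed} preserves the inequality
  $\|u\|\leq2\epsilon$, and the solution satisfies it. Both assertions
  follow, since $e^{1/4}<2$.
\end{proof}

The next formula is that of classical second order perturbation theory.

\begin{lemm}
  \label{lemm:variation}
  Let $F=O(3)$. The coefficient of $\varepsilon^2$ in the normal form of
  $h(w)+\varepsilon F$ is
  \[
  -\frac12\sum_{l\neq0}\pr{l}{\partial_w}
  \left(\frac{F_lF_{-l}}{\pr{l}{\nabla h}}\right).
  \]
  Consequently, if $F^\pm=O(3)$, the coefficient of
  $\varepsilon_+\varepsilon_-$ in the normal form of
  $h(w)+\varepsilon_+F^++\varepsilon_-F^-$ is
  \begin{equation}
    \label{equ:variation}
    -\sum_{l\neq0}\pr{l}{\partial_w}
    \left(\frac{F^+_lF^-_{-l}}{\pr{l}{\nabla h}}\right).
  \end{equation}
\end{lemm}
\begin{proof}
  With $\chi=\sum_{l\neq0}F_l/\pr{l}{\nabla h}$ we have, modulo
  $\varepsilon^3$,
  \[
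  e^{\varepsilon\ad_\chi}(h+\varepsilon F)
  =h+\varepsilon F_0+\varepsilon^2G,\qquad
  G=\{\chi,F_0\}+\tfrac12\{\chi,\pi F\}.
  \]
  A second conjugation, generated by $\varepsilon^2L^{-1}\pi G$, replaces
  $G$ by $G_0$. Since the normal form depends polynomially on the Taylor
  coefficients, it equals $h+\varepsilon F_0+\varepsilon^2G_0$ modulo
  $\varepsilon^3$. Now $G_0=\frac12\sum_{l\neq0}\{\chi_l,F_{-l}\}$, and
  \eqref{equ:brackets} gives the first formula. The second follows by
  polarisation, the summand being unchanged under $l\mapsto-l$.
\end{proof}

\section{Upper bound}
\label{sec:upper}

We prove here the first part of Theorem~\ref{theo:main}. We may assume that
$\tau(\lambda)$ is finite. Let $\sigma>1+\tau(\lambda)$. Then $\sigma>0$,
and there is $\gamma>0$ such that
$|\pr{l}{\lambda}|\geq\gamma|l|^{1-\sigma}$ for all $l\neq0$. Choose an
integer $d$ with $\sigma(d-2)/2>2+\sigma$.

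After composing $H$ with the time-one flow of a polynomial Hamiltonian (a
truncation of the series $\chi$ of Section~\ref{sec:normal}), we may assume
that $H=h(w)+R$, where $h$ is a polynomial and $R=O(d)$ is convergent. There
is a constant $C$, independent of $D$, such that for all small $\rho$
\[
\|R\|\leq C\rho^d,\qquad
\|\pr{l}{\nabla h}-\pr{l}{\lambda}\|\leq C|l|\rho^2 .
\]

Take $D=2m$ and $\rho^2=\gamma D^{-\sigma}/(2C)$. For $0<|l|\leq D$ we get
$C|l|\rho^2\leq\frac12|\pr{l}{\lambda}|$. The geometric series then shows
that $\|\pr{l}{\nabla h}^{-1}\|\leq2D^\sigma/\gamma$. So we can take
$M=2D^\sigma/\gamma$ and $\epsilon=C\rho^d$ in Lemma~\ref{lemm:estimate}:
by the choice of $d$, the condition $8D^2M\epsilon\leq\rho^2$ holds for
large $m$. For large $m$ the polynomial $h$ has no term of degree $m$, and
the lemma gives $|N_m(H)|\rho^{2m}\leq2\epsilon\leq1$. In other words
\[
|N_m(H)|\leq\bigl(2C\gamma^{-1}(2m)^\sigma\bigr)^m .
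\]
Hence $s(H)\leq\sigma$, as required.

\section{Two cubic models}
\label{sec:models}

Our lower bound comes from coupling one oscillator, whose frequency varies
with its action, to a chain made of the other degrees of freedom. For each
of the two we need to know that the high harmonics are not too small.

\paragraph{The oscillator.}
Let $\lambda_0\neq0$ and consider, on $\CM^2$,
\[
H^{\mathrm{osc}}=\lambda_0xy+x^2y+xy^2 .
\]
By the isochore Morse lemma \cite{vey}, there are a holomorphic symplectic
germ $\Phi_0$ tangent to the identity and a holomorphic germ $g$ such that
$H^{\mathrm{osc}}\circ\Phi_0=g(xy)$. Lemma~\ref{lemm:variation} gives
$g(w)=\lambda_0w-3w^2/\lambda_0+\cdots$, so the frequency $\nu=g'$ satisfies
\begin{equation}
  \label{equ:twist}
  \nu(0)=\lambda_0,\qquad \nu'(0)\neq0 .
\end{equation}
For $l\in\ZM$ we define a function of $w=xy$, divisible by $w^{|l|}$, by
\[
M_l(w)=(x^2\circ\Phi_0)_l\;(y^2\circ\Phi_0)_{-l}.
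\]

\begin{lemm}
  \label{lemm:oscillator}
  There is a constant $C$ such that, on the disc $|w|\leq1/C$, all the
  $M_l$ are holomorphic and
  \[
  |M_l(w)|\leq C\,2^{-|l|}\quad(l\in\ZM),\qquad
  |M_K(w)|\geq(|w|/C)^K\quad(K\geq C).
  \]
\end{lemm}
\begin{proof}
  Suppose that $\Phi_0$ is holomorphic near the closed bidisc of radius
  $a<|\lambda_0|/2$. Cauchy's inequalities give
  $|M_l(w)|\leq C(|w|/a^2)^{|l|}$ for $|w|\leq a^2$, whence the first bound.

  For the second, put $f(X,w)=(x\circ\Phi_0)(X,w/X)$, for $|X|$ close to $a$
  and $w$ small. For $K>0$, the part of weight $K$ of $x^2\circ\Phi_0$ is
  $x^Ku_K(w)$, where
  \begin{equation}
    \label{equ:uK}
    u_K(w)=\frac1{2i\pi}\oint_{|X|=a}f(X,w)^2\,X^{-K-1}\,dX .
  \end{equation}
  Along the flow, $\dot x=x(\lambda_0+x+2y)$, and hence
  $\dot x^2=x^2(\lambda_0+x)^2+4xH^{\mathrm{osc}}$. Thus $v=1/x$ satisfies
  $\dot v^2=(\lambda_0v+1)^2+4H^{\mathrm{osc}}v^3$. Differentiating, we find
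  that $v=1/f$ is a solution of
  \begin{equation}
    \label{equ:ode}
    \nu(w)^2(X\partial_X)^2v=\lambda_0^2v+\lambda_0+6g(w)v^2 .
  \end{equation}

  The map $\Phi_0$ preserves the branch $\{y=0\}$ of the zero level. So for
  $w=0$ we have $\lambda_0X\partial_Xf=f(\lambda_0+f)$ with $f=X+\cdots$,
  which gives $v(X,0)=1/X-1/\lambda_0$. This solution is holomorphic on
  $\CM\setminus\{0\}$. We integrate \eqref{equ:ode} along the rays issuing
  from the circle $|X|=a$. By holomorphic dependence on initial conditions
  and parameters, $v$ extends holomorphically to a neighbourhood of the
  annulus $a\leq|X|\leq2|\lambda_0|$ for small $w$. By Rouch\'e's theorem it
  has exactly one zero $X_0(w)$ there. This zero is simple, and
  $X_0(0)=\lambda_0$.

  Hence $f^2$ has a single pole in the annulus, with polar part
  \[
  \frac{A(w)}{(X-X_0)^2}+\frac{B(w)}{X-X_0},
  \]
  where $A$, $B$ are holomorphic and $A(0)\neq0$. Moving the contour in
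  \eqref{equ:uK} to $|X|=2|\lambda_0|$, we obtain, uniformly for small $w$,
  \[
  u_K=\bigl((K+1)A-BX_0\bigr)X_0^{-K-2}+O\bigl(|2\lambda_0|^{-K}\bigr).
  \]
  Since $|X_0|\leq\frac32|\lambda_0|$ for small $w$, we have
  $|u_K|\geq|2\lambda_0|^{-K}$ for large $K$. The same argument applies to
  $y^2\circ\Phi_0$, with $x$ and $y$ exchanged and time reversed. Thus
  $|M_K(w)|\geq|w|^K|2\lambda_0|^{-2K}$.
\end{proof}

\paragraph{The chain.}
Let $\lambda'=(\lambda_1,\dots,\lambda_r)$, $r\geq1$, be non-resonant with
\emph{finite} exponent. With $w'=(w_1,\dots,w_r)$, consider
\[
H^{\mathrm{ch}}=\sum_{j=1}^rw_j\bigl(\lambda_j+\alpha_jx_j+\beta_jx_{j+1}
+\tilde\alpha_jy_j+\tilde\beta_jy_{j+1}\bigr).
\]
Here $\alpha_j,\beta_j,\tilde\alpha_j,\tilde\beta_j$ are parameters, and the
terms in $\beta_r$, $\tilde\beta_r$ are omitted. Let $N'$ be the normal form
of $H^{\mathrm{ch}}$, and $\Phi'$ the formal normalising map given by
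\eqref{equ:fixed} with $h=\pr{\lambda'}{w'}$. Their coefficients are
polynomials in the parameters.

Let $K\geq2$, and let $k'=(k_1,\dots,k_r)$ be integers with
$1\leq k_j\leq K$. Put $\kappa=k_1+\dots+k_r$ and
\[
\mu=\prod_{j\leq r}\alpha_j^{k_j-1}\prod_{j<r}\beta_j,\qquad
\tilde\mu=\prod_{j\leq r}\tilde\alpha_j^{k_j-1}\prod_{j<r}\tilde\beta_j .
\]
Both monomials have degree $\kappa-1$. For $l'\in\ZM^r$ and $p\geq0$, set
\[
T_{l',p}=(x_1\circ\Phi')_{l'}\;(y_1\circ\Phi')_{-l'}\;
\pr{l'}{\lambda'-\nabla N'}^p,
\]
and let $A_{l',p}\in\CM$ be the coefficient of $\mu\tilde\mu\,(w')^{k'}$ in
$T_{l',p}$.

\begin{lemm}
  \label{lemm:chain}
  There is a constant $C$, depending only on $\lambda'$, such that:
  \begin{enumerate}
  \item the coefficient of $\mu\tilde\mu$ in $T_{l',p}$ is homogeneous of
    degree $\kappa$ in $w'$;
  \item $A_{l',p}=0$ unless $p<\kappa$, $|l_j|\leq k_j$ for all $j$, and
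    $l'\neq-k'$;
  \item $|A_{l',p}|\leq K^{CK}$;
  \item $A_{k',p}=0$ for $p\geq1$, and $|A_{k',0}|\geq K^{-CK}$.
  \end{enumerate}
\end{lemm}
\begin{proof}
  Each parameter multiplies a cubic monomial whose weight is a basis vector
  of $\ZM^r$ or its opposite. By \eqref{equ:monomials}, in the iteration
  \eqref{equ:fixed} each occurrence of a parameter raises the degree in
  $(x,y)$ by one and adds this vector to the weight. So the coefficient of
  $\mu\tilde\mu$ in $T_{l',p}$ has degree $2+2(\kappa-1)$ in $(x,y)$, which
  is 1. As $T_{l',p}$ vanishes to order $p+1$ in $w'$, this coefficient is
  zero for $p\geq\kappa$.

  By the same remark, a term of $x_1\circ\Phi'$ has weight $l'$ given by
  \begin{equation}
    \label{equ:weights}
    \begin{aligned}
      l_1&=1+\deg\alpha_1-\deg\tilde\alpha_1,\\
      l_j&=\deg\alpha_j+\deg\beta_{j-1}
      -\deg\tilde\alpha_j-\deg\tilde\beta_{j-1}\qquad(j\geq2),
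    \end{aligned}
  \end{equation}
  where $\deg$ denotes the exponent of a parameter in this term. If its
  monomial in the parameters divides $\mu\tilde\mu$, then $|l_j|\leq k_j$
  for all $j$, and $l_1\geq2-k_1$. This proves 2.

  For 3, let all the parameters have modulus one, and apply
  Lemma~\ref{lemm:estimate} with $D=2\kappa+1$ and $\epsilon=4r\rho^3$.
  Since $\lambda'$ has finite exponent, we can take for $M$ a fixed power of
  $K$, and then for $\rho$ a fixed negative power of $K$. Up to the degrees
  that contribute to $A_{l',p}$, each of the $p+2$ factors of $T_{l',p}$
  then has norm at most a fixed power of $K$. The coefficient of $(w')^{k'}$
  is bounded by $\rho^{-2\kappa}$ times the product of these norms. Since
  $p<\kappa\leq rK$, Cauchy's inequality in the parameters gives 3.

  It remains to prove 4. By \eqref{equ:weights}, the only divisor of
  $\mu\tilde\mu$ that occurs in $(x_1\circ\Phi')_{k'}$ is $\mu$. Its
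  coefficient has weight $k'$ and degree $\kappa$, so it equals $c\,x^{k'}$
  for some $c\in\CM$. Likewise only $\tilde\mu$ occurs in
  $(y_1\circ\Phi')_{-k'}$, with a coefficient $\tilde c\,y^{k'}$. Every term
  of $\lambda'-\nabla N'$ contains a parameter. Hence $A_{k',p}=0$ for
  $p\geq1$, and $A_{k',0}=c\tilde c$.

  To compute $c$ we set $\tilde\alpha=\tilde\beta=0$. Counting weights and
  degrees as above, we see that now $N'=\pr{\lambda'}{w'}$ and that
  $f_j=x_j\circ\Phi'$ depends only on $x$. With
  $\Delta=\sum\lambda_ix_i\partial_{x_i}$, the identity
  $\{N',f_j\}=\{H^{\mathrm{ch}},x_j\}\circ\Phi'$ reads
  \begin{equation}
    \label{equ:chain}
    \Delta f_j=f_j(\lambda_j+\alpha_jf_j+\beta_jf_{j+1}),\qquad
    f_j=x_j+O(2).
  \end{equation}
  By non-resonance these equations determine $f_r,\dots,f_1$ in turn, and
  $f_j$ involves only the variables and parameters of index at least $j$.
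  Put $q_j=\alpha_j/\lambda_j$. For $\beta_j=0$ the solution is
  $\varphi_j=x_j/(1-q_jx_j)$. If we write
  $f_j=\varphi_j+\beta_j\varphi_j^2\eta$ modulo $\beta_j^2$, then
  \eqref{equ:chain} becomes
  \[
  (\Delta+\lambda_j)\eta=f_{j+1}\,(1/x_j-q_j).
  \]
  A term $z$ of $f_{j+1}$ with $\Delta z=\Omega z$ therefore contributes
  \[
  \frac{z}{(1-q_jx_j)^2}
  \left(\frac{x_j}{\Omega}-\frac{q_jx_j^2}{\Omega+\lambda_j}\right)
  =z\sum_{i\geq1}q_j^{i-1}\,
  \frac{\Omega+i\lambda_j}{\Omega(\Omega+\lambda_j)}\,x_j^i
  \]
  to $\varphi_j^2\eta$. With $\Omega_j=k_j\lambda_j+\dots+k_r\lambda_r$,
  descending induction from $f_r=\varphi_r$ gives
  \[
  c=\prod_{j\leq r}\lambda_j^{1-k_j}\;\prod_{j<r}
  \frac{\Omega_j}{\Omega_{j+1}(\Omega_{j+1}+\lambda_j)} .
  \]
  For $\alpha=\beta=0$ the series $y_j\circ\Phi'$ satisfy the same equations
  in the variables $y$, so $\tilde c=c$. The denominators are $O(K^2)$, and
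  $|\Omega_j|$ is at least a fixed negative power of $K$ because $\lambda'$
  has finite exponent. This gives the lower bound.
\end{proof}

\section{Lower bound}
\label{sec:lower}

We first rule out a better estimate that would hold \emph{uniformly} on
cubic Hamiltonians. Fix any norm $|\cdot|$ on $\mathcal{C}$.

\begin{prop}
  \label{prop:uniform}
  Let $s\geq0$. Assume that there is a constant $C$ such that
  $|N_m(H_2+P)|\leq(Cm^s)^m$ for all $m\geq1$ and all $P\in\mathcal{C}$ with
  $|P|\leq1$. Then $s\geq1+\tau(\lambda)$.
\end{prop}
\begin{proof}
  By homogeneity the hypothesis holds on every bounded subset of
  $\mathcal{C}$, with another constant. Suppose that $s<1+\tau(\lambda)$.
  Then $\tau(\lambda)\neq-1$, so $\tau(\lambda)\geq1/2$. Increasing $s$, we
  may assume that $1<s<1+\tau(\lambda)$.

  \medskip
  1. \emph{Choice of a resonance.} The hypothesis passes to every subfamily
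  of $(\lambda_1,\dots,\lambda_n)$, since $P$ can be taken independent of
  the other variables. We replace $\lambda$ by a minimal subfamily of
  exponent greater than $s-1$. It has at least two entries, and each of its
  proper subfamilies has exponent at most $s-1$.

  Fix $t$ with $s-1<t<\tau(\lambda)$. There are integer vectors $k$ with
  $K=|k|$ arbitrarily large such that $\delta=|\pr{k}{\lambda}|$ satisfies
  \begin{equation}
    \label{equ:best}
    \delta\leq K^{-t},\qquad
    |\pr{l}{\lambda}|\geq\delta\quad\text{for }0<|l|\leq K .
  \end{equation}
  Indeed, take a large $\hat k$ with
  $|\pr{\hat k}{\lambda}|\leq|\hat k|^{-t}$, and let $k$ minimise
  $|\pr{k}{\lambda}|$ over $0<|k|\leq|\hat k|$. Then $\delta\to0$ as
  $|\hat k|\to\infty$, which forces $K\to\infty$.

  For large $K$ no entry of $k$ vanishes, because the proper subfamilies
  have exponent less than $t$. The symplectic map
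  $(x_j,y_j)\mapsto(y_j,-x_j)$ changes the sign of $\lambda_j$ and preserves
  the hypothesis. So, after passing to a subsequence, changing signs and
  renumbering, we can write
  \[
  \lambda=(\lambda_0,\lambda'),\qquad k=(K,k'),\qquad
  1\leq k_j\leq K\quad(1\leq j\leq r),
  \]
  where $\lambda'$ has finite exponent. From now on $K$ is large, $C$
  denotes constants independent of $k$, and
  \[
  \Lambda=K\ln(K/\delta).
  \]
  Note that $K^{CK}\leq e^{C\Lambda}$.

  \medskip
  2. \emph{A coefficient of the normal form.} With the notation of
  Section~\ref{sec:models}, consider the cubic Hamiltonian
  \[
  H^{\mathrm{osc}}(x_0,y_0)+H^{\mathrm{ch}}
  +\varepsilon_+x_0^2x_1+\varepsilon_-y_0^2y_1 .
  \]
  Let $b(w_0)=\sum b_mw_0^m$ be the coefficient of
  $\varepsilon_+\varepsilon_-\mu\tilde\mu\,(w')^{k'}$ in its normal form. The
  hypothesis and Cauchy's inequality in the parameters give a constant
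  $C_0$, independent of $k$, such that
  \begin{equation}
    \label{equ:bm}
    |b_m|\leq\bigl(C_0(m+\kappa)^s\bigr)^{m+\kappa}\qquad(m\geq0).
  \end{equation}

  To compute $b$, we compose with $\Phi_0\times\Phi'$ and apply
  \eqref{equ:variation} to $h=g(w_0)+N'(w')$. For $l=(l_0,l')$ put
  \[
  \theta_l(w_0)=l_0\nu(w_0)+\pr{l'}{\lambda'}
  =\pr{l}{\lambda}+l_0\bigl(\nu(w_0)-\lambda_0\bigr).
  \]
  Then $\pr{l}{\nabla h}=\theta_l-\pr{l'}{\lambda'-\nabla N'}$, so the
  coefficient of $\varepsilon_+\varepsilon_-$ is
  \[
  -\sum_{l\neq0}\sum_{p\geq0}
  \bigl(l_0\partial_{w_0}+\pr{l'}{\partial_{w'}}\bigr)
  \left(\frac{M_{l_0}(w_0)\,T_{l',p}}{\theta_l(w_0)^{p+1}}\right).
  \]
  By the first point of Lemma~\ref{lemm:chain}, the derivatives in $w'$ give
  $\mu\tilde\mu$ a coefficient of degree $\kappa-1$ in $w'$. They do not
  contribute to $b$. Writing $w$ for $w_0$, we obtain $b=-dS/dw$, where
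  \begin{equation}
    \label{equ:S}
    S(w)=\sum_{l\in I}\;\sum_{p<\kappa}
    \frac{l_0\,M_{l_0}(w)\,A_{l',p}}{\theta_l(w)^{p+1}} .
  \end{equation}
  Here $I$ is the set of $l$ with $l_0\neq0$, $l'\neq-k'$, and
  $|l_j|\leq k_j$ for $1\leq j\leq r$. In particular $S(0)=0$.

  \medskip
  3. \emph{The poles of $S$.} By \eqref{equ:twist}, $\theta_k$ has a zero
  $w_*$ with $|w_*|$ comparable to $\delta/K$. Let $\mathbb{D}$ be the closed
  disc of centre $0$ and radius $\rho=2|w_*|$. There is a constant
  $C_1\geq1$ such that $|\nu-\lambda_0|\leq C_1\delta/K$ on $\mathbb{D}$. Call
  $l\in I$ \emph{close} if
  \[
  |\pr{l}{\lambda}|\leq2C_1|l_0|\,\delta/K .
  \]
  The vector $k$ is close. If $l$ is not close, then
  $|\theta_l|\geq\delta/K$ on $\mathbb{D}$.

  The number of close vectors is bounded independently of $k$. Indeed, a
  close $l$ satisfies $|l_0\lambda_0|\leq2C_1|l_0|\delta/K+CK$. Hence
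  $|l|\leq CK$ and $|\pr{l}{\lambda}|\leq C\delta$. The cube $|l|\leq CK$ is
  covered by a bounded number of cubes of side $K$. On each of these, the
  numbers $\pr{l}{\lambda}$ are at mutual distance at least $\delta$, by
  \eqref{equ:best}. Only a bounded number of them fit in a disc of radius
  $C\delta$.

  A close vector $l\neq k$ is not proportional to $k$. For if $l=ak$, then
  $|a|\leq1$ because $|l_1|\leq k_1$, and then $|a|\geq1$ by
  \eqref{equ:best}; but $-k\notin I$. So $Kl-l_0k$ is a non-zero integer
  vector of size at most $CK^2$, and its entry of index $0$ vanishes. As
  $\lambda'$ has finite exponent,
  \begin{equation}
    \label{equ:separation}
    |\theta_l(w_*)|=\frac{|\pr{Kl-l_0k}{\lambda}|}{K}\geq K^{-C}.
  \end{equation}

  We clear the poles by means of
  \[
  E=\theta_k\prod_{l\text{ close},\ l\neq k}\theta_l^{\,\kappa}.
  \]
  For close $l$ we have $|\theta_l|\leq C\delta\leq1$ on $\mathbb{D}$. By the
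  last point of Lemma~\ref{lemm:chain}, the only term of \eqref{equ:S} with
  $l=k$ has $p=0$. Thus every term of $ES$ is holomorphic on $\mathbb{D}$.
  The upper bounds of Lemmas~\ref{lemm:oscillator} and~\ref{lemm:chain} show
  that the sum converges uniformly there, with
  \begin{equation}
    \label{equ:above}
    \sup_{\mathbb{D}}|ES|\leq K^{CK}(K/\delta)^\kappa\leq e^{C\Lambda}.
  \end{equation}
  In particular the formal series $S$ is the Taylor series at $0$ of a
  meromorphic function on this disc. All terms of $ES$ with $l\neq k$
  contain the factor $\theta_k$, and so vanish at $w_*$. The lower bounds of
  the same two lemmas, together with \eqref{equ:separation}, give
  \begin{equation}
    \label{equ:below}
    |(ES)(w_*)|=K\,|M_K(w_*)|\,|A_{k',0}|
    \prod_{l\text{ close},\ l\neq k}|\theta_l(w_*)|^\kappa
    \geq e^{-C\Lambda}.
  \end{equation}

  \medskip
  4. \emph{Comparison.} Let $m_0=\lceil B\Lambda\rceil$, where the constant
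  $B\geq r$ will be chosen below; thus $m_0\geq\kappa$. Suppose that
  \begin{equation}
    \label{equ:small}
    C_0(2m_0)^s\rho\leq1/2 .
  \end{equation}
  Let $S_0$ be the Taylor polynomial of $S$ of degree $m_0$. By
  \eqref{equ:bm} and \eqref{equ:small},
  \[
  \sup_{\mathbb{D}}|S_0|\leq\sum_{m<m_0}(2\rho)^{-m-\kappa}\rho^{m+1}
  \leq\rho^{-\kappa}\leq e^{C\Lambda},
  \]
  with $C$ independent of $B$. The holomorphic function $E(S-S_0)$ vanishes
  to order at least $m_0$ at the origin. Its value at $w_*$ is $(ES)(w_*)$,
  since $E(w_*)=0$. The Schwarz lemma, with \eqref{equ:above} and
  \eqref{equ:below}, yields
  \[
  e^{-C\Lambda}\leq2^{-m_0}e^{C\Lambda},
  \]
  again with $C$ independent of $B$. This is false if $B\ln2>2C$.

  We fix such a $B$. Then \eqref{equ:small} fails for all large $K$, which
  means that $Z=K/\delta$ satisfies $Z\leq C(K\ln Z)^s$. By
  \eqref{equ:best}, $K\leq Z^{1/(1+t)}$, so
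  \[
  Z\leq C\,Z^{s/(1+t)}(\ln Z)^s .
  \]
  Since $s<1+t$ and $Z\to\infty$, this is a contradiction.
\end{proof}

We can now prove the second part of Theorem~\ref{theo:main}. As in
\cite{perez-marco}, the tool is the Bernstein--Walsh--Siciak inequality (see
\cite[Chapter 5]{klimek}): if $\mathcal{K}\subset\mathcal{C}$ is compact and
not pluripolar, there is a constant $A\geq1$ such that every polynomial $q$
on $\mathcal{C}$ satisfies
\begin{equation}
  \label{equ:bernstein}
  \sup_{|P|\leq1}|q(P)|\leq A^{\deg q}\,\sup_{\mathcal{K}}|q| .
\end{equation}

The set of $P$ with $s(H+P)<1+\tau(\lambda)$ is the union of the compact
sets
\[
\mathcal{K}_{s,C}=\bigl\{P:\ |P|\leq C,\quad
|N_m(H+P)|\leq(Cm^s)^m\text{ for all }m\geq1\bigr\},
\]
where $C$ is a positive integer and $s$ is rational with
$0\leq s<1+\tau(\lambda)$. Suppose that one of them is not pluripolar. We
apply \eqref{equ:bernstein} to the coefficients of $N_m(H+P)$. There are at
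most $(m+1)^n$ of them, each of degree at most $2m-2$ in $P$. We obtain
$|N_m(H+P)|\leq(C'm^s)^m$ for all $|P|\leq1$. By \eqref{equ:top},
\[
N_m(H_2+P)=\frac1{2\pi}\int_0^{2\pi}
N_m(H+e^{i\phi}P)\,e^{-i(2m-2)\phi}\,d\phi ,
\]
so the same bound holds for $N_m(H_2+P)$. This contradicts
Proposition~\ref{prop:uniform}. Hence all the $\mathcal{K}_{s,C}$ are
pluripolar, and so is their union. Outside this union,
$s(H+P)=1+\tau(\lambda)$ by Section~\ref{sec:upper}, and the theorem is
proved.

\section{Further remarks}
\label{sec:further}

\paragraph{Real Hamiltonians.}
A real analytic Hamiltonian with non-resonant eigenvalues is brought into
$\mathcal{H}_\lambda$ by a complex linear symplectic map. Under this map the
real cubic polynomials become a real form of $\mathcal{C}$. So
Theorem~\ref{theo:main} and Corollary~\ref{coro:alternative} hold for
Lebesgue almost every \emph{real} cubic $P$.

The order can be expressed in terms of the Williamson type. Suppose there
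are $n_e$ elliptic blocks ($\lambda_j=i\omega_j$), $n_h$ hyperbolic blocks
($\lambda_j=\xi_j\in\RM$) and $n_f$ focus-focus blocks (pairs
$a_j\pm ib_j$). Then
\[
\pr{k}{\lambda}=\pr{k^{\mathrm{re}}}{(\xi,a)}
+i\pr{k^{\mathrm{im}}}{(\omega,b)},
\]
where $k\mapsto(k^{\mathrm{re}},k^{\mathrm{im}})$ is an injective
endomorphism of $\ZM^n$ whose image contains $2\ZM^n$. It follows that
$\tau(\lambda)$ is the larger of the exponents of the real vectors $(\xi,a)$
and $(\omega,b)$, an empty vector being omitted. A non-resonant real vector
with $d\geq2$ entries has exponent at least $d-1$ by Dirichlet's theorem,
with equality almost everywhere by the Borel--Cantelli lemma. Put
\[
d=n_f+\max(n_e,n_h).
\]
If $d=1$, we are in one of the two classical cases and the normal form
always converges. If $d\geq2$, its typical Gevrey order is at least $d$, and
exactly $d$ for almost all eigenvalues of the given type. For instance, a
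focus-focus block alone never produces divergence. Coupled with one
oscillator, or with a second focus-focus block, it typically gives order
$2$. For comparison, the same two arguments give the typical order $n/2$ for
almost every $\lambda\in\CM^n$, $n\geq3$.

\paragraph{Topological genericity.}
Let $\mathcal{B}$ be a Banach space of convergent series $R=O(3)$ which
contains $\mathcal{C}$ and on which the Taylor coefficients are continuous.
For $0\leq s<1+\tau(\lambda)$ and $C>0$, the set of $R\in\mathcal{B}$ such
that $|N_m(H_2+R)|\leq(Cm^s)^m$ for all $m$ is closed. It has empty interior
by Theorem~\ref{theo:main}. Hence $s(H_2+R)=1+\tau(\lambda)$ on a dense
$G_\delta$ subset of $\mathcal{B}$.

\paragraph{The exceptional set.}
When $\tau(\lambda)\neq-1$, the exceptional set contains every $P$ for which
$H+P$ is analytically integrable \cite{ito}. Our argument does not describe
this set further, and it does not decide whether the normal form of one
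given Hamiltonian diverges.

\end{document}
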